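\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}

\begin{document}

\title{On holomorphic mappings of strictly pseudoconvex domains in positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract. We prove that a proper holomorphic mapping between smooth strictly pseudoconvex domains in $\C^n$ and $\C^N$, $N<2n$, is smooth up to the boundary if and only if its differential is bounded below in the Kobayashi metrics near the boundary. The main step is a rigidity theorem for holomorphic immersions of balls.}

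MSC: 32H02, 32H35, 32H40.

Key words: strictly pseudoconvex domain, proper holomorphic mapping, boundary regularity, Kobayashi metric, positive codimension.

\section{Introduction}

The boundary behavior of proper holomorphic mappings between strictly pseudoconvex domains of the same dimension is well understood. Ch. Fefferman \cite{F} proved that a biholomorphism is smooth up to the boundary when the boundaries are smooth. Boundaries of finite smoothness were studied by S. Pinchuk and S. Khasanov \cite{PiKh} and by Y. Khurumov \cite{Kh}. For $C^2$ boundaries A. Sukhov \cite{Su} obtained H\"older continuity with every exponent less than $1$. These theorems assume nothing about the mapping at the boundary.

When the target has larger dimension such statements are false. M. Hakim \cite{Ha} and A. Dor \cite{Do} constructed proper mappings $\B^n\to\B^{n+1}$ which are continuous, but not smooth, up to the boundary. The known theorems therefore start from a mapping which already has several derivatives on the boundary. For real analytic boundaries, F. Forstneri\v c \cite{Fo} proved that a smooth mapping extends holomorphically across a dense open part of the boundary, and X. Huang \cite{Hu1} showed that the class $C^{N-n+1}$ suffices. Extension at every point was obtained by N. Mir \cite{Mi} for mappings into balls, and by Pinchuk and Sukhov \cite{PiSu} for smooth mappings of low codimension. For smooth boundaries, S. Berhanu and M. Xiao \cite{BX} proved that a mapping of class $C^{N-n+1}$ is smooth on a dense open part of the boundary. For balls, Huang's linearity theorem \cite{Hu2} requires the class $C^2$; see \cite{HPS} for H\"older mappings with many symmetries.

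We show that for $N<2n$ the regularity assumption can be replaced by a condition inside the domain. Let $\kappa_\Omega$ be the Kobayashi--Royden metric. We call a holomorphic mapping $f:\Omega\to\Omega'$ a {\it uniform immersion} on a set $X\subset\Omega$ if for some $c>0$
\begin{equation}\label{unif}
\kappa_{\Omega'}(f(x),df(x)v)\ge c\,\kappa_\Omega(x,v),\qquad x\in X,\ v\in\C^n .
\end{equation}
The main theorem is as follows.

\begin{thm}\label{Main}
Let $\Omega\subset\C^n$ and $\Omega'\subset\C^N$ be bounded strictly pseudoconvex domains with $C^\infty$ boundaries, where $2\le n\le N<2n$. For a proper holomorphic mapping $f:\Omega\to\Omega'$ the following are equivalent:
\begin{itemize}
\item[(i)] $f$ is a uniform immersion outside a compact subset of $\Omega$;
\item[(ii)] $f\in C^\alpha(\overline\Omega)$ for some $\alpha>1/2$;
\item[(iii)] $f\in C^\infty(\overline\Omega)$.
\end{itemize}
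\end{thm}

Every biholomorphism satisfies (i), so this contains Fefferman's theorem. If the boundaries are real analytic, then by \cite{PiSu} each of the conditions implies that $f$ extends holomorphically past $\overline\Omega$. The proof rests on the following result.

\begin{thm}\label{Rigid}
Let $n\le N<2n$. A holomorphic mapping $F:\B^n\to\B^N$ which is a uniform immersion on $\B^n$ coincides, up to automorphisms of the balls, with $x\mapsto(x,0)$.
\end{thm}

S. Feder \cite{Fe} proved that holomorphic immersions $\Pp^n\to\Pp^N$ are linear for $N<2n$. H.-D. Cao and N. Mok \cite{CM} proved the analogous statement for compact quotients of the ball. Both proofs use Chern classes. Theorem \ref{Rigid} needs no group, and it implies the theorem of Cao and Mok, since an immersion of a compact manifold is uniform. Both of our theorems fail for $N=2n$, see Section \ref{Final}. We do not know whether (i) can be weakened to the injectivity of $df$ near the boundary, and we do not treat boundaries of finite smoothness.

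The proof has two parts. The first is a minimum principle for the least singular value of $df$, which holds precisely because $N<2n$. It gives Theorem \ref{Rigid} (Section \ref{Balls}) and the H\"older regularity with every exponent less than $1$ (Section \ref{Holder}). In the second part we rescale a nonsmooth mapping at its critical H\"older exponent (Section \ref{Scaling}) and exclude the limit by a Liouville theorem (Section \ref{Liouville}).

Several ingredients come from earlier work. We use Pinchuk's scaling method (see \cite{PSS}), the Chern--Lu formula \cite{Lu}, and the scheme of L. Simon's proof of the Schauder estimates \cite{Si}. Isometric subballs already occur in \cite{CM}. Lemma \ref{Approx} is a form of E. Stein's anisotropic estimates \cite{St}, and Lemma \ref{Orth} is a variant of Huang's lemma \cite{Hu2}. Rationality along Segre varieties goes back to \cite{Fo}, and our exclusion of poles is an analog of the theorem of J. Cima and T. Suffridge \cite{CS}.

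\section{Terminology and notations}\label{Not}

The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in its first argument. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for a two-sided estimate. Subscripts often denote holomorphic derivatives; thus $u_v=\partial u(v)$.

Fix a smooth strictly plurisubharmonic defining function $\rho$ of $\Omega$, with Levi form $L_\rho$. Put $\delta=-\rho$ and $u=\log\delta$, and consider the K\"ahler metric
$$g=-\partial\bar\partial u,\qquad g(v)=\delta^{-1}L_\rho(v)+|u_v|^2 .$$
It is comparable with $\kappa_\Omega^2$, see \cite{Gr}. For $g$-unit vectors its curvature satisfies (\cite{Kl,CY})
\begin{equation}\label{curv}
R(\xi,\bar\xi,\eta,\bar\eta)=-1-|g(\xi,\eta)|^2+O(\delta).
\end{equation}
We have $g^{k\bar l}=O(\delta)$, $\sum_l g^{k\bar l}\rho_{\bar l}=O(\delta^2)$ and $1-O(\delta)\le|\partial u|_g\le1$. Differentiating $g$, we get for the Christoffel symbols and the covariant Hessian
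\begin{equation}\label{chris}
\Gamma(v,v)=-2u_vv+O(|v|^2),\qquad \nabla^2u(v,v)=u_v^2+O(|v|^2),
\end{equation}
where the errors are Euclidean. Let $\rho'$ and $g'$ be the same objects for $\Omega'$. Given $f$, put
$$\delta'=-\rho'\circ f,\qquad u'=\log\delta',\qquad\varphi=u'-u,\qquad h=f^*g'=g-\partial\bar\partial\varphi .$$

Write points of $\C^n$ as $x=(z,w)\in\C^{n-1}\times\C$. The variables $z,\bar z$ have weight $1$, and $w,\bar w$ have weight $2$. Set $\|x\|=|z|+|w|^{1/2}$ and $T_r(z,w)=(rz,r^2w)$. The lines $z={\rm const}$ are called {\it vertical}. For $p\in b\Omega$, an affine change of coordinates followed by a quadratic shear $w\mapsto w+q(z)$ gives {\it normalized coordinates}. In them $p=0$, the inner unit normal is $(0,i)$, and locally
$$\Omega=\{\im w>\phi(z,\re w)\},\qquad \phi=|z|^2+O(\|x\|^3),$$
with all derivatives of $\phi$ bounded uniformly in $p$. As $r\to0$, the domains $T_r^{-1}\Omega$ converge smoothly to the Siegel domain $\Hh=\{\im w>|z|^2\}$, which is biholomorphic to the ball. The rescaled metrics $g$ converge in $C^\infty_{loc}$ to the squared Kobayashi metric of $\Hh$.

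Let $f$ be proper and $x_j\to b\Omega$. Rescale $\Omega$ at $x_j$ and $\Omega'$ at $f(x_j)$. Since $h\lesssim g$, a subsequence of the rescaled mappings converges to a holomorphic mapping of Siegel domains. In particular, all covariant derivatives of $h$ and $d\varphi$ are bounded. We shall use interpolation in the following form: if a tensor with bounded covariant derivatives of all orders is $O(\varepsilon)$ on a $g$-ball of radius $1$, then its derivatives at the center are $O(\varepsilon^\theta)$ for each $\theta<1$.

\section{Uniform immersions of balls}\label{Balls}

Here we prove Theorem \ref{Rigid}. The Kobayashi norm of a ball is given by
$$|v|_x^2=\frac1{1-|x|^2}\Big(|v|^2+\frac{|\langle v,x\rangle|^2}{1-|x|^2}\Big).$$
Let $\sigma\in(0,1]$ be the best constant in (\ref{unif}) for $F$. If $\sigma=1$, we normalize $F(0)=0$, and the equality case of the Schwarz lemma shows that $F$ is a linear isometry. Suppose that $\sigma<1$.

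\subsection{An extremal mapping}

Let $\mathcal E$ be the set of pairs $(G,\xi)$, where $G:\B^n\to\B^N$ is holomorphic, $G(0)=0$,
\begin{equation}\label{low}
|dG(x)v|_{G(x)}\ge\sigma|v|_x\quad\mbox{for all }x,v,
\end{equation}
and $\xi$ is a unit vector with $|dG(0)\xi|=\sigma$. By homogeneity and Montel's theorem, $\mathcal E$ is nonempty and compact. Let $e<n$ be the largest multiplicity of the singular value $1$ of $dG(0)$ on $\mathcal E$; possibly $e=0$. By compactness there is $\theta<1$ such that the $(e+1)$-st largest singular value of $dG(0)$ is at most $\theta$ on $\mathcal E$.

Fix $(G,\xi_0)\in\mathcal E$ with multiplicity $e$. Write $x=(t,y)\in\C^e\times\C^{n-e}$ and $G=(G_1,G_2)\in\C^e\times\C^{N-e}$. After unitary changes, the Schwarz lemma gives $G(t,0)=(t,0)$. The contraction $dG(t,0)$ is isometric on $\C^e\times0$, so it maps the orthogonal complement into the orthogonal complement. Therefore
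\begin{equation}\label{leaf}
G(t,y)=(t,a(t)y)+O(|y|^2),\qquad |a(t)y|\ge\sigma|y| .
\end{equation}
We have $\xi_0\in0\times\C^{n-e}$ and $v_0:=dG(0)\xi_0\in0\times\C^{N-e}$.

\subsection{An estimate along holomorphic arcs}

\begin{lemma}\label{Arc}
Let $t,Y,\xi,\tau,V$ be holomorphic functions of $\zeta$ near $0\in\C$ such that
$$dG(t,\tau Y)\xi=v_0+\tau V .$$
Assume that $\xi(0)=\xi_0$, $\tau(0)=0$, $\tau\not\equiv0$ and $V(0)\in0\times\C^{N-e}$. Then
$$\sigma^2(1-\theta^2)|Y(0)|^2\le(1-|t(0)|^2)|V(0)|^2 .$$
\end{lemma}

\proof Put $t_0=t(0)$. Both balls have automorphisms $(t,y)\mapsto(\psi(t),c(t)y)$, where $\psi(t_0)=0$ and $c(t)=\sqrt{1-|t_0|^2}/(1-\langle t,t_0\rangle)$. Conjugate $G$ by them, push $\xi$ forward, and divide it by $c(G_1(t,\tau Y))$. We get data of the same kind with $t_0=0$ and with the same $\xi_0$, $v_0$, $V(0)$, while $Y(0)$ is multiplied by $(1-|t_0|^2)^{-1/2}$. The new pair $(G,\xi_0)$ lies in $\mathcal E$. So we may assume that $t_0=0$ and $\|a(0)\|\le\theta$.

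With $x=(t,\tau Y)$ and $v=v_0+\tau V$, inequality (\ref{low}) reads
\begin{equation}\label{logs}
\log\frac{1-|G|^2}{1-|x|^2}+\log\Big(|\xi|^2+\frac{|\langle\xi,x\rangle|^2}{1-|x|^2}\Big)
\le\log\Big(\frac{|v|^2}{\sigma^2}+\frac{|\langle v,G\rangle|^2}{\sigma^2(1-|G|^2)}\Big).
\end{equation}
Put $A=|\langle\xi_0,(0,Y(0))\rangle|^2$. We estimate the three terms up to $o(|\tau|^2)$ as $\zeta\to0$.

By (\ref{leaf}), the first term is at least $(1-\theta^2)|Y(0)|^2|\tau|^2$.

Write $\xi=\lambda(\xi_0+\eta)$ with $\eta\perp\xi_0$ and $\lambda(0)=1$. Since $|\langle\eta,x\rangle|=o(|\eta|)$, the second term is at least $\log|\lambda|^2+A|\tau|^2$.

Since $\xi_0$ is an eigenvector of $dG(0)^*dG(0)$ with eigenvalue $\sigma^2$, we have $|\langle v,G\rangle|^2=\sigma^4A|\tau|^2+o(|\tau|^2)$. So the right side is at most
$$\log|1+\sigma^{-2}\tau\langle V,v_0\rangle|^2+(\sigma^{-2}|V(0)|^2+\sigma^2A)|\tau|^2 .$$

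The two logarithms that remain are harmonic in $\zeta$ and vanish at $0$. We average (\ref{logs}) over small circles and use $\sigma^2A\le A$. \qed

\subsection{End of the proof}

In the open set of all $(t,Y,\xi,\tau,V)$ with $(t,\tau Y)\in\B^n$, let $W$ be the closure of the manifold
$$\{\tau\ne0,\quad dG(t,\tau Y)\xi=v_0+\tau V\}.$$
It is an analytic set of pure dimension $2n+1$. Each of its points is the center of a holomorphic arc in $W$ along which $\tau\not\equiv0$.

Fix $Y_0\ne0$. For a suitable $\xi_1\in\C^e\times0$ we have
$$dG(0,\tau Y_0)(\xi_0+\tau\xi_1)=v_0+\tau V_0+O(\tau^2),\qquad V_0\in0\times\C^{N-e}.$$
Hence $(0,Y_0,\xi_0,0,V_0)\in W$. Let $S$ be an irreducible component of $W\cap\{\tau=0,\ V=V_0\}$ through this point. Then
$$\dim S\ge(2n+1)-1-N\ge1 .$$
On $S$ we have $dG(t,0)\xi=v_0$, so $|\xi|\le1$ by (\ref{leaf}). The maximum principle gives $\xi\equiv\xi_0$ on $S$. Thus Lemma \ref{Arc} applies at every point of $S$, and $|Y|^2\lesssim1-|t|^2$ on $S$. It follows that $|Y|$ attains its maximum on $S$, so $Y\equiv Y_0$. But then $S$ is compact, which is impossible. Theorem \ref{Rigid} is proved.

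\section{H\"older regularity}\label{Holder}

\begin{prop}\label{PropH}
Let $f$ satisfy condition (i) of Theorem \ref{Main}. Then $f\in C^\alpha(\overline\Omega)$ for every $\alpha<1$. Moreover, let $x$ tend to $b\Omega$, and let $v$ be a unit complex tangent vector at the boundary point nearest to $x$. Then $|df(x)v|\asymp1$ and $\partial\rho'(f(x))\,df(x)v\to0$.
\end{prop}

\proof Put $\epsilon=|h-g|+|\nabla df|+\delta+\delta'$, the norms being taken in $g$ and $g'$.

\smallskip
{\it Step 1: $\epsilon\to0$ at the boundary.} Every scaling limit of $f$ is a uniform immersion of balls, hence an isometry by Theorem \ref{Rigid}. So $|h-g|\to0$. The Chern--Lu formula and (\ref{curv}) give
\begin{equation}\label{bochner}
\Delta_g\,{\rm tr}_gh=|\nabla df|^2+O(|h-g|+\delta+\delta').
\end{equation}
By interpolation, $|\nabla df|\to0$.

\smallskip
{\it Step 2: a Riccati equation.} Let $\nu$ be the inner unit normal at $p\in b\Omega$. Along the segment $p+\tau\nu$ put $y=\tau\varphi_\nu$. By (\ref{chris}) for both domains,
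$$\nabla^2\varphi(\nu,\nu)=(u'_\nu)^2-u_\nu^2+O(\epsilon/\tau^2).$$
Using the formula for $\Gamma$, we get $\varphi_{\nu\nu}=\varphi_\nu^2+O(\epsilon/\tau^2)$. Also $\varphi_{\nu\bar\nu}=O(\epsilon/\tau^2)$. Hence
\begin{equation}\label{ricc}
\tau\frac{dy}{d\tau}=y+y^2+O(\epsilon),\qquad\tau\frac{d\varphi}{d\tau}=2\re y .
\end{equation}
Further, $\tau u_\nu=1/2+O(\tau)$ and $|u'_\nu|^2\le h(\nu)$, so $|y+1/2|\le1/2+O(\epsilon)$. For $b=-\re y$ we obtain
$$|y|^2\le b+O(\epsilon),\qquad \tau\,db/d\tau\ge b(1-b)-O(\epsilon).$$

Fix a small $\theta>0$, and choose $\tau_0$ so that $\epsilon$ is much smaller than $\theta$ for $\tau\le\tau_0$. If $b(\tau_1)\ge\theta$, then $b\ge3/4$ on $[C\tau_1,\tau_0]$, with $C$ depending only on $\theta$. By (\ref{ricc}), $\varphi(p+\tau_1\nu)\ge\frac32\log(1/\tau_1)-C$. But $\varphi\le\log(C/\tau)$, because $\delta'$ is bounded. So $\tau_1$ is bounded below in terms of $\theta$.

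Thus $y\to0$ uniformly as $\tau\to0$. In particular, $\delta'\lesssim\delta^\beta$ for every $\beta<1$.

\smallskip
{\it Step 3: $|h-g|\lesssim\delta^\beta$ for every $\beta\in(0,1)$.} Let $\sigma_+^2$ and $\sigma_-^2$ be the largest and the least eigenvalue of $h$ with respect to $g$. We work in a thin collar of $b\Omega$. Since $|\partial u|_g\le1$,
\begin{equation}\label{barrier}
\partial\bar\partial\delta^\beta\le-\beta(1-\beta)\delta^\beta g .
\end{equation}

Take a holomorphic disc through a point $x$ with unit tangent vector $\eta$. Let $\xi$ be a holomorphic vector field along it such that $\xi(x)$ is a unit eigenvector with eigenvalue $\sigma^2$. Put $\mu=\log(h(\xi)/g(\xi))$, and denote by $\perp$ the components orthogonal to $\xi$ and to $df\,\xi$, respectively. By (\ref{curv}), at $x$
\begin{multline}\label{hess}
\mu_{\eta\bar\eta}=h(\eta)-1+(\sigma^2-1)|g(\xi,\eta)|^2-|(\nabla_\eta\xi)^\perp|^2\\
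+\sigma^{-2}\big|\big(\nabla df(\eta,\xi)+df\,\nabla_\eta\xi\big)^\perp\big|^2+O(\delta^\beta).
\end{multline}

Suppose that $\log\sigma_+^2-K\delta^\beta$ has a positive interior maximum at $x$. Take $\sigma=\sigma_+$, $\eta=\xi(x)$ and $\nabla_\eta\xi=0$. Then $\mu_{\eta\bar\eta}\ge-C\delta^\beta$, which contradicts (\ref{barrier}) if $K$ is large. For large $K$ our function is negative on the inner boundary of the collar, and it tends to $0$ at $b\Omega$. Hence $\log\sigma_+^2\le K\delta^\beta$.

Now suppose that $\log\sigma_-^2+K'\delta^\beta$ has a negative interior minimum at $x$, and take $\sigma=\sigma_-$. Since $N-n<n$, there is a unit vector $\eta$ for which $\nabla df(\eta,\xi)$ lies in the image of $df$. Choose $\nabla_\eta\xi$ so that $\nabla df(\eta,\xi)+df\,\nabla_\eta\xi=0$. Then (\ref{hess}) gives $\mu_{\eta\bar\eta}\le\sigma_+^2-1+C\delta^\beta\le C'\delta^\beta$. This again contradicts (\ref{barrier}) for large $K'$. Hence $\log\sigma_-^2\ge-K'\delta^\beta$.

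\smallskip
{\it Step 4.} By Step 3, (\ref{bochner}) and interpolation, $\epsilon\lesssim\delta^\gamma$ for every $\gamma\in(0,1/2)$. For small $\tau$, (\ref{ricc}) yields $\tau\,d|y|/d\tau\ge\frac34|y|-C\tau^\gamma$. Integrating from $\tau$ up to a fixed $\tau_0$, we get $|y|\lesssim\tau^\gamma$. So $\varphi$ is bounded, that is, $\delta'\asymp\delta$.

The remaining norms are Euclidean. From $h\lesssim g$ we get $|df|\lesssim\delta^{-1/2}$. For a unit vector $v$ we have $|\varphi_v|\lesssim\delta^{\gamma-1}$: for $v=\nu$ this is the estimate of $y$, and for complex tangential $v$ even $|\varphi_v|\lesssim\delta^{-1/2}$. By (\ref{chris}),
$$f_{vv}=\nabla df(v,v)+2\varphi_vf_v+O(|df|+|df|^2)=O(\delta^{\gamma-3/2}).$$
Therefore $f\in C^{\gamma+1/2}(\overline\Omega)$.

Finally, $\partial u'$ has $g$-norm at most $1+o(1)$, and its value on $\nu/\sqrt{g(\nu)}$ tends to $1$. Hence $u'_v=o(\delta^{-1/2})$ for a unit complex tangential $v$. Since $L_{\rho'}(df\,v)/\delta'+|u'_v|^2=h(v)\asymp1/\delta$, the last two assertions follow. \qed

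\section{Scaling at the critical exponent}\label{Scaling}

\subsection{Two estimates}

We work in normalized coordinates, in the part $D$ of the domain which lies in a neighborhood of the origin. This neighborhood may be shrunk finitely many times, independently of the base point and of the functions considered. Fix a small $r>0$ and put $\lambda=r+\|x\|$. An estimate holds {\it admissibly} if for every $a>0$ it holds on $\{\delta\ge a\lambda^2\}$, with a constant depending on $a$. No constant depends on $r$.

\begin{lemma}\label{Approx}
Let $1<t<2k$, where $k$ is an integer and $t$ is not. Let $H$ be holomorphic in $D$, with $|H|\le1$ and, admissibly, $|\partial_w^kH|\lesssim\lambda^{t-2k}$. Let $P$ be the part of weight less than $t$ of the Taylor series of $H$ at $(0,ir^2)$. Then $P$ has bounded coefficients, and $|H-P|\lesssim\lambda^t$ admissibly. If moreover $|\partial_w^kH|\lesssim\lambda^{t-1}\delta^{1/2-k}$ in $D$, then $|H-P|\lesssim\lambda^t$ in $D$.
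\end{lemma}

\proof We claim that $\partial_z^\gamma\partial_w^l(H-P)$ is admissibly $O(\lambda^{t-\nu})$, where $\nu=|\gamma|+2l$. For $l\ge k$ this is the Cauchy estimate on polydiscs of radii $c\lambda$ and $c\lambda^2$. For the other derivatives with $\nu>t$ we use descending induction on $l$, integrating vertically from a fixed height down to $x$.

The derivatives with $\nu<t$ vanish at $(0,ir^2)$. For them we use descending induction on $\nu$. We integrate from $(0,ir^2)$ up to $(0,iC\lambda^2)$, then along a segment to $x+(0,iC\lambda^2)$, and then down to $x$. This proves the claim. Applied on a fixed interior ball, it bounds the coefficients of $P$.

For the last assertion, apply Taylor's formula in $w$ to $H-P$ on the segment from $x+(0,i\lambda^2)$ to $x$. The remainder is at most $C\lambda^{t-1}\int_0^{\lambda^2}\tau^{-1/2}d\tau$. \qed

\begin{lemma}\label{Schwarz}
Let $\G=\sum_{|\beta|\le d}\bar z^\beta G_\beta$, where the $G_\beta$ are holomorphic in $D$ and continuous on $\overline D$, and let $|\G|\le1$. Suppose that $2\re\G=\psi+e$ on $b\Omega\cap\overline D$, where $\|\psi\|_{C^{k+1}}\le1$. Then
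\begin{equation}\label{poisson}
|\partial_w^k\G(z,w)|\lesssim1+\int_{(z,\omega)\in b\Omega\cap\overline D}\frac{|e(z,\omega)|}{|\omega-w|^{k+1}}\,|d\omega| .
\end{equation}
If $|e|\le\lambda^T$ with $0<T<2k$, then $|\partial_w^kG_\beta|\lesssim\lambda^{T-|\beta|-2k}$ admissibly.
\end{lemma}

\proof On each vertical line $\G$ is holomorphic. So (\ref{poisson}) is the usual estimate for the derivatives of a Poisson integral in a smooth planar domain. If $|e|\le\lambda^T$, its right side is admissibly $O(\lambda^{T-2k})$. For fixed $w$, the function $\partial_w^k\G$ is annihilated by $\Delta_z^{d+1}$. Interior estimates on a ball of radius $c\lambda$ bound its derivatives $\partial_{\bar z}^\beta$ by $C\lambda^{T-|\beta|-2k}$. We recover the functions $\partial_w^kG_\beta$ from them by descending induction on $|\beta|$. \qed

\subsection{The limit problem}

On $\Hh$ we put $\delta=\im w-|z|^2$. Let $s\ge2$ be real, $d=[s]$ and $k=d+2$. A {\it model pair} of order $s$ consists of a holomorphic mapping $R:\Hh\to\C^N$ and a function $\G=\sum_{|\beta|\le d}\bar z^\beta G_\beta$ with $G_\beta$ holomorphic in $\Hh$. We require that $R$ and $\G$ be continuous on $\overline\Hh$ and that
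\begin{itemize}
\item[(a)] $|\partial_w^kR|\lesssim\delta^{s/2-k}$ on $\Hh$;
\item[(b)] $|R|^2+2\re\G$ coincides on $b\Hh$ with a polynomial $\pi$;
\item[(c)] the components of $R$ and the functions $G_\beta$ with $|\beta|=d$ span a space of dimension at most $n-1$ modulo holomorphic polynomials.
\end{itemize}

\begin{prop}\label{Blowup}
If $f$ satisfies condition (i) of Theorem \ref{Main} and $f\notin C^\infty(\overline\Omega)$, then there is a model pair with $\partial_w^kR\not\equiv0$.
\end{prop}

\proof {\it Step 1: the choice of points.} Let $s=\sup\{t:f\in C^{t/2}(\overline\Omega)\}$. By Proposition \ref{PropH}, $2\le s<\infty$. In this proof let $\delta$ be the distance to the boundary, and put $\mu=\delta^k|\nabla^kf|$ with Euclidean derivatives. By the Hardy--Littlewood lemma, $s$ is the supremum of the $t$ for which $\mu\lesssim\delta^{t/2}$.

For a large integer $j$ and $\varepsilon>0$, the function $\mu/\max(\delta^{(s+1/j)/2},\varepsilon\delta^{(s-1/j)/2})$ attains its maximum in $\Omega$. This maximum tends to infinity as $\varepsilon\to0$. Taking $\varepsilon$ small, we get a point $x_j$ such that $r=\sqrt{\delta(x_j)}$ and $\sigma=\mu(x_j)$ satisfy
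\begin{equation}\label{peak}
r<1/j,\qquad r^{s+1/j}\le\sigma\le r^{s-1/j},\qquad
\mu\le\sigma\max_\pm\big(\sqrt\delta/r\big)^{s\pm1/j}\ \mbox{ on }\Omega .
\end{equation}
We use normalized coordinates at the boundary point $p_j$ nearest to $x_j$, so that $x_j=(0,ir^2)$. We may assume that $p_j\to p$.

Fix $t\in(s,d+1)$ such that $2t$ is not an integer, and put $K=\sigma r^{-t}$. Then $1\le K\le r^{-2(t-s)}$ for large $j$. We take $t$ so close to $s$ that
\begin{equation}\label{small}
K^{3d+3}r^{d+1-t}\to0 .
\end{equation}
By (\ref{peak}), $|\partial_w^kf|\lesssim K\lambda^{t-1}\delta^{1/2-k}$. Lemma \ref{Approx} gives a polynomial $P$ of weight at most $d$, with coefficients $O(K)$, such that $|f-P|\lesssim K\lambda^t$. Put
$$R_j=\sigma^{-1}(f-P)\circ T_r .$$

The mappings $R_j$ are uniformly bounded on bounded sets. By (\ref{peak}) and vertical integration, they are uniformly $1/2$-H\"older along vertical lines there. So a subsequence converges to a mapping $R$, uniformly up to the boundary on bounded sets. (We identify the rescaled boundaries with $b\Hh$ by vertical projection.) By (\ref{peak}), $R$ satisfies (a).

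In the equality $\sigma=r^{2k}|\nabla^kf(x_j)|$, the polynomial $P$ and all derivatives of $R_j$ other than $\partial_w^k$ contribute $o(\sigma)$. Hence $\partial_w^kR(0,i)\ne0$.

\smallskip
{\it Step 2: the equation.} Extend $\rho'$ from a neighborhood of $\overline{\Omega'}$ to a smooth function with compact support, and consider the covector $A=\partial\rho'(P)$ on $b\Omega$. Expand it in $z,\bar z,\re w$ up to weight $d$, and substitute $\re w=w-i\phi$ repeatedly. We get
$$A=\sum_{|\beta|\le d}\bar z^\beta A_\beta+O(K^{d+1}\|x\|^{d+1}),$$
where $A_\beta$ is a holomorphic polynomial of weight at most $d-|\beta|$ with coefficients $O(K^d)$. Put $H_\beta=A_\beta\cdot(f-P)$ and $\mathcal H=\sum\bar z^\beta H_\beta$. Since $\rho'\circ f=0$ on $b\Omega$, Taylor's formula gives there
\begin{equation}\label{eq}
\rho'(P)+2\re\mathcal H+e=0,
\end{equation}
where
$$e=2\re\Big(\big(A-\sum\bar z^\beta A_\beta\big)\cdot(f-P)\Big)+\int_0^1(1-\tau)\,d^2\rho'\big(P+\tau(f-P)\big)[f-P,f-P]\,d\tau .$$

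Put $K_1=K^2/r$. By (\ref{small}),
$$|e|\lesssim K^2\lambda^{2t}+K^{d+2}\lambda^{d+1+t}\lesssim K_1\lambda^{2t+1},\qquad
\|\rho'(P)\|_{C^{k+1}}+|H_\beta|\lesssim K_1 .$$
Since $2t+1<2k$, Lemmas \ref{Schwarz} and \ref{Approx} apply. They give polynomials $Q_\beta$ of weight less than $2t+1$, with coefficients $O(K_1)$, such that $|H_\beta-Q_\beta|\lesssim K_1\lambda^{2t+1-|\beta|}$ admissibly. Hence the functions
$$G_{j,\beta}=\sigma^{-2}r^{|\beta|}(H_\beta-Q_\beta)\circ T_r$$
are locally uniformly bounded in $\Hh$. We may assume that they converge to functions $G_\beta$.

By (\ref{small}), $\sigma^{-1}(A-\sum\bar z^\beta A_\beta)\circ T_r\to0$ and $P\circ T_r\to f(p)$ in $C^1$ on bounded sets. So the functions $e_j=\sigma^{-2}e\circ T_r$ are locally uniformly $1/2$-H\"older along the vertical boundary curves. They converge locally uniformly to $L(R)+2\re B(R)$, where $L$ is the Levi form of $\rho'$ at $f(p)$ and $B$ is a holomorphic quadratic form.

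Apply (\ref{poisson}) to $\mathcal H$, after moving the value of $e$ at the nearest point of the curve into the smooth term. For $\G_j=\sum\bar z^\beta G_{j,\beta}$ this gives $|\partial_w^k\G_j|\lesssim\delta^{1/2-k}$ on bounded sets. Therefore $\G_j\to\G=\sum\bar z^\beta G_\beta$ uniformly up to the boundary on bounded sets.

By (\ref{eq}), on the rescaled boundary
$$e_j+2\re\G_j=-\sigma^{-2}\Big(\rho'(P)+2\re\sum\bar z^\beta Q_\beta\Big)\circ T_r .$$
The right side differs from its Taylor polynomial of weight $2d+2$ by
$$O\big(\sigma^{-2}r^{2d+3}(K^{2d+3}+K_1)\big)=o(1).$$
So its limit is a polynomial. We add $B(R)$ to $G_0$ and choose coordinates in $\C^N$ in which $L=|\cdot|^2$. This proves (b).

\smallskip
{\it Step 3: the dimension.} In this step ``polynomial'' means a holomorphic polynomial of degree at most $2d+2$, and estimates are taken on a fixed ball relatively compact in $\Hh$. By construction,
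\begin{equation}\label{lin}
G_{j,\beta}=\sigma^{-1}r^{|\beta|}(A_\beta\circ T_r)\cdot R_j+\mbox{polynomial}.
\end{equation}
Since $\sigma/r\le Kr$, it follows that $A_\beta(0)\cdot R_j$ is a polynomial up to $O(K^dr)$ for $|\beta|\le1$.

These $n$ covectors $A_\beta(0)$ are $\partial\rho'(P(0))$ and the Levi pairings with the vectors $\partial_{z_i}P(0)=\partial_{z_i}f(x_j)+o(1)$. By the last assertions of Proposition \ref{PropH}, they are bounded and uniformly linearly independent. Let $R_j'$ be the orthogonal projection of $R_j$ to their common kernel, which has dimension $N-n$. Then $R_j-R_j'$ is a polynomial up to $O(K^dr)$.

For $|\beta|=d$ the covector $A_\beta$ is constant. So (\ref{lin}) shows that $G_{j,\beta}$ is a linear combination of the components of $R_j'$, plus a polynomial, plus an error $O(\sigma^{-1}r^{d+1}K^{2d})$. This error tends to $0$ by (\ref{small}). Thus, modulo polynomials, the functions in (c) are limits of elements of spaces of dimension at most $N-n\le n-1$. This proves (c). \qed

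\section{A Liouville theorem}\label{Liouville}

\begin{prop}\label{Liou}
For every model pair the mapping $R$ is a polynomial.
\end{prop}

\subsection{Preparations}

For $\xi\in\C^{n-1}$ put $Z_\xi=\sum\xi_j\partial_{z_j}+2i\langle\xi,z\rangle\partial_w$. We write $Z_j$ when $\xi$ is a basis vector. These fields annihilate $\delta$ and commute with each other and with $\partial_w$. Also $Z_\xi$ commutes with $\bar Z_\eta$ when $\xi\perp\eta$. The Heisenberg translations preserve the fields $Z_\xi$ and the class of model pairs. Let $\mathcal P$ be the ring of finite sums $\sum\bar z^\gamma g_\gamma$ with $g_\gamma$ holomorphic in $\Hh$. It is invariant under the $Z_\xi$.

For $y=(\zeta,\omega)$, let $Q_y=\{w-\bar\omega=2i\langle z,\zeta\rangle\}$ be the Segre hyperplane. The relation $x\in Q_y$ is the orthogonality relation in $\Pp^n$ of a nondegenerate Hermitian form. Its null points are the points of $b\Hh$ and one point at infinity, whose orthogonal is the hyperplane at infinity. The reflection in $b\Hh$ is $x^*=(z,\bar w+2i|z|^2)$.

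\begin{lemma}\label{Orth}
Let $X$ be an irreducible subvariety of a projective space equipped with a nondegenerate Hermitian form. Let $\phi,\psi:X_0\to\C^l$ be regular mappings on a nonempty Zariski open set $X_0\subset X$, where $l\le\dim X$. Suppose that $\langle\phi(x),\psi(y)\rangle=0$ whenever $x\perp y$. Then either this product vanishes identically, or $X\subset b^\perp$ for some $b\in X$. The second case is impossible if the form is definite.
\end{lemma}

\proof Suppose that $\langle\phi(x_0),\psi(y)\rangle\ne0$ for generic $y$. The set where $\phi$ is a nonzero multiple of $\phi(x_0)$ has dimension at least $\dim X-l+1\ge1$, so it contains a curve $\gamma$. For generic $y\in X$ the hyperplane $y^\perp$ misses $\gamma$, but it meets the projective closure $\overline\gamma$. So $y$ is orthogonal to one of the finitely many points of $\overline\gamma\setminus\gamma$. Since $X$ is irreducible, one such point $b$ serves for all $y$. \qed

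Suppose that $R$ is not a polynomial. After a unitary change, $R=(R',\mbox{polynomial})$, where the $a\ge1$ components of $R'$ are independent modulo polynomials. By (c), the terms of $\G$ with $|\beta|=d$ add up to
$$\langle R',p(z)\rangle+\sum_{\nu=1}^{m}X_\nu\,\overline{q_\nu(z)}+\mbox{polynomial},\qquad a+m\le n-1,$$
where $p$ and the $q_\nu$ are homogeneous polynomials of degree $d$ and the $X_\nu$ are holomorphic. We replace $R$ by $R'+p$, complete the square and change $\pi$. So we may assume that $R$ takes values in $\C^a$ and that these terms add up to $\sum X_\nu\bar q_\nu$.

Let $\mathcal C$ be an irreducible component of the cone $\{q_1=\dots=q_m=0\}\subset\C^{n-1}$. Then
$$\dim\mathcal C\ge n-1-m\ge a,\qquad \bar Z_\xi^d\G=0\ \mbox{ for }\xi\in\mathcal C .$$

Extend $\pi$ from $b\Hh$ by substituting $\re w=\bar w+i|z|^2$, so that $\bar\pi\in\mathcal P$. Put $\K=|R|^2+2\re\G-\pi$. This function is continuous on $\overline\Hh$ and vanishes on $b\Hh$. Hence its derivatives along the fields $Z_\xi$, $\bar Z_\eta$ have zero boundary values in the sense of distributions. They grow at most like a power of $1/\delta$, since $R$ is holomorphic and $\G$ is polyharmonic.

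Suppose that either $l=d$ and $\xi,\eta\in\mathcal C$, or $l>d$ and $\xi,\eta$ are arbitrary. Then in $\Hh$
\begin{align}
\bar Z_\eta^l\K&=\langle R,Z_\eta^lR\rangle-\bar\phi\quad\mbox{with }\phi\in\mathcal P,\label{refl}\\
Z_\xi^l\bar Z_\eta^l\K&=\langle Z_\xi^lR,Z_\eta^lR\rangle-Z_\xi^l\bar Z_\eta^l\pi\quad\mbox{if }\xi\perp\eta.\label{gauss}
\end{align}

By (a) and the Cauchy estimates, $|\partial_w^kZ^\alpha R|\lesssim\delta^{(s-|\alpha|)/2-k}$; it suffices to check this on the line $z=0$ and to translate. By vertical integration, locally near $b\Hh$
\begin{equation}\label{growth}
|\partial_wR|+|Z_\xi^dR|+\delta^{1/2}|Z_jZ_\xi^dR|\lesssim\log(1/\delta).
\end{equation}
If $s>d$, then $Z_\xi^dR$ is locally bounded.

Let $\varrho\le a$ be the maximum over $x\in\Hh$ of the dimension of the span of the vectors $Z_\xi^dR(x)$, $\xi\in\mathcal C$.

\subsection{The degenerate case}

\begin{lemma}\label{Deg}
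If $\varrho<\dim\mathcal C$, then $R$ extends holomorphically across some point of $b\Hh$.
\end{lemma}

\proof Consider the finite dimensional space of restrictions to $\mathcal C\times\mathcal C$ of polynomials $\Gamma(\xi,\bar\eta)$ of bidegree $(d,d)$. Let $\mathcal M$ be the algebraic cone of its elements of rank at most $\varrho$. Denote by res the further restriction to $\{\xi\perp\eta\}$. By Lemma \ref{Orth}, applied to the projectivization of $\mathcal C$, the linear mapping res does not vanish on $\mathcal M\setminus\{0\}$. Hence
\begin{equation}\label{proper}
\|\Gamma\|\lesssim\|{\rm res}\,\Gamma\|\quad\mbox{on }\mathcal M .
\end{equation}
The fibers of res in $\mathcal M$ are therefore compact affine varieties, and so they are finite.

Put $\Gamma_x(\xi,\bar\eta)=\langle Z_\xi^dR(x),Z_\eta^dR(x)\rangle$, so that $\Gamma_x\in\mathcal M$. For $\xi\perp\eta$ in $\mathcal C$ put $S_x(\xi,\bar\eta)=Z_\xi^d\bar Z_\eta^d\pi(x)$. By (\ref{gauss}), $Z_\xi^d\bar Z_\eta^d|R|^2=S$ on $b\Hh$ in the sense of distributions.

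\smallskip
{\it The functions $Z_\xi^dR$, $\xi\in\mathcal C$, are locally bounded near $b\Hh$.} Only the case $s=d$ needs proof. After a translation, consider the point $x=(0,ir^2)$. Lemma \ref{Approx} with $t=d+1/2$, applied to $r^{1/2}R$, gives $R=P+R_1$, where $|R_1|\lesssim r^d$ on $\{\|\cdot\|\le r\}$. Here $P$ is the Taylor polynomial of weight $d$ at $x$, so $Z_\xi^dP$ is the constant $v(\xi)=Z_\xi^dR(x)$. For $\xi\perp\eta$ in $\mathcal C$, on $b\Hh$ we have
$$\langle v(\xi),v(\eta)\rangle+\langle Z_\xi^dR_1,v(\eta)\rangle+\langle v(\xi),Z_\eta^dR_1\rangle+Z_\xi^d\bar Z_\eta^d|R_1|^2=S .$$
Integrate against a bump function of integral $1$ at the scale $r$, and move the derivatives onto it. We get $\|{\rm res}\,\Gamma_x\|\lesssim1+\|\Gamma_x\|^{1/2}$. By (\ref{proper}), $\Gamma_x$ is bounded.

\smallskip
By Fatou's theorem on vertical lines and dominated convergence, $\Gamma_x$ has boundary values, and ${\rm res}\,\Gamma_x=S_x$ for almost every $x\in b\Hh$. The set of pairs $(x,\Gamma)$, with $x\in b\Hh$, $\Gamma\in\mathcal M$ positive semidefinite and ${\rm res}\,\Gamma=S_x$, is semialgebraic and has finite fibers over $b\Hh$. Each such $\Gamma$ is the sum of the squared moduli of $\varrho<\dim\mathcal C$ homogeneous polynomials. So $\Gamma(\xi,\bar\xi)=0$ for some $\xi\in\mathcal C\setminus\{0\}$.

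By semialgebraic choice and analytic cell decomposition, there is a real analytic mapping $\xi(x)\in\mathcal C\setminus\{0\}$ on an open part of $b\Hh$ such that $Z_{\xi(x)}^dR(x)=0$ on a set of positive measure. We translate a density point of this set to the origin.

Write $\xi(x)^{\otimes d}=\sum_\nu c_\nu(x)\,\xi_\nu^{\otimes d}$ with fixed $\xi_\nu\in\mathcal C$ and real analytic $c_\nu$. Substituting $\re w=w-i|z|^2$, we regard the $c_\nu$ as convergent series in $z,\bar z,w$. The function $\sum c_\nu Z_{\xi_\nu}^dR$ is bounded and holomorphic on the vertical lines near the origin. By the boundary uniqueness theorem it vanishes for a set of $z$ of positive measure. Being real analytic in $\Hh$, it vanishes identically near the origin.

By polarization, for every small $\zeta\in\C^{n-1}$ the mapping $R$ solves the holomorphic linear equation
$$\sum_\nu c_\nu(z,\bar\zeta,w)\Big(\sum_j\xi_{\nu,j}\partial_{z_j}+2i\langle\xi_\nu,\zeta\rangle\partial_w\Big)^dR=0 .$$
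The coefficient of $\partial_w^d$ at the origin is $(2i\langle\xi(0),\zeta\rangle)^d+O(|\zeta|^{d+1})$, which is nonzero for a suitable $\zeta$. So $b\Hh$ is noncharacteristic at the origin. Zerner's theorem \cite[Theorem 9.4.7]{Ho} states that a holomorphic solution of a linear equation with holomorphic coefficients extends across a noncharacteristic point of a $C^1$ boundary. This proves the lemma. \qed

\subsection{Rationality}

We claim that near some boundary point there are mappings $v_\nu=Z_{\xi_\nu}^lR$, $\nu=1,\dots,a$, for which (\ref{refl}) holds with $\eta=\xi_\nu$, and
\begin{equation}\label{nondeg}
\Delta:=\det(v_1,\dots,v_a)\not\equiv0,\qquad|\partial_wR|+|v_\nu|+\delta^{1/2}|Z_jv_\nu|\lesssim\log(1/\delta).
\end{equation}

If $\varrho\ge\dim\mathcal C$, then $\varrho=a$. We take $l=d$ and use (\ref{growth}).

Otherwise, by Lemma \ref{Deg}, $R$ is holomorphic near an open set $U\subset b\Hh$. For large $l$, (\ref{gauss}) gives $\langle Z_\xi^lR,Z_\eta^lR\rangle=0$ on $U$ for all $\xi\perp\eta$ in $\C^{n-1}$. By Lemma \ref{Orth}, at each point of $U$ the vectors $Z_\xi^lR$ either all vanish or span a space of dimension at least $n-1\ge a$. If they vanish throughout $U$, then they vanish in $\Hh$. By polarization, $R$ is then a polynomial of degree less than $l$ on every hyperplane $Q_y$, and so it is a polynomial. This was excluded, and the claim follows.

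\begin{lemma}\label{Rat}
The mapping $R$ is rational.
\end{lemma}

\proof We use the following fact. Let $\Psi$ be smooth in $\Hh$, of power growth in $1/\delta$, with zero boundary values in the sense of distributions. If $|\partial_w\Psi|\lesssim\delta^{\theta-1}$ near a boundary point, where $0<\theta<1$, then $|\Psi|\lesssim\delta^\theta$ near this point.

Indeed, extend $\Psi$ and $\partial_w\Psi$ by zero, and subtract from $\Psi$ the Cauchy transform in $w$ of a cutoff of $\partial_w\Psi$. This transform is $\theta$-H\"older in $w$. The difference is antiholomorphic in $w$ on both sides of $b\Hh$, and its two boundary values agree. So it is antiholomorphic in $w$ across $b\Hh$, and it is locally bounded because of the power growth. Thus the extended function $\Psi$ is $\theta$-H\"older in $w$.

Apply this to the functions $\Psi_\nu=\langle R,v_\nu\rangle-\bar\phi_\nu$ given by (\ref{refl}), and to $\bar Z_j\Psi_\nu$. Their derivatives in $w$ are $\langle\partial_wR,v_\nu\rangle$ and $\langle\partial_wR,Z_jv_\nu\rangle$. By (\ref{nondeg}), $\Psi_\nu=O(\delta^{7/8})$ and $\bar Z_j\Psi_\nu=O(\delta^{3/8})$. Cramer's rule gives $\Phi\in\mathcal P^a$ such that
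\begin{equation}\label{cramer}
\bar\Delta R-\bar\Phi=O(\delta^{3/4}),\qquad\overline{Z_j\Delta}\,R-\overline{Z_j\Phi}=O(\delta^{1/4}).
\end{equation}
We eliminate $R$ and use $Z_j\Delta=O(\delta^{-5/8})$. It follows that $\Delta Z_j\Phi-\Phi Z_j\Delta$ tends to $0$ on an open part of $b\Hh$. This mapping is holomorphic on vertical lines, so it vanishes identically.

Hence $\bar\Phi/\bar\Delta$ is annihilated by $\partial_w$ and by all $\bar Z_j$. Near a point where $\Delta\ne0$, it therefore equals $\tilde R(x^*)$ for a holomorphic mapping $\tilde R$. Write $\Phi=\sum\bar z^\gamma\Phi_\gamma$ and $\Delta=\sum\bar z^\gamma\Delta_\gamma$. Polarization gives
$$\tilde R(x)=\sum z^\gamma\overline{\Phi_\gamma(y)}\Big/\sum z^\gamma\overline{\Delta_\gamma(y)},\qquad x\in Q_y .$$
So $\tilde R$ is rational on an open family of hyperplanes, and hence on an open family of lines. In suitable affine coordinates it is rational in each variable separately. By Hurwitz's theorem \cite[Ch. IX]{BM} it is rational.

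Now (\ref{cramer}) says that $\overline{\Delta(x)}\,(R(x)-\tilde R(x^*))\to0$ at the boundary. If $R\ne\tilde R$, then $\Delta\to0$ on an open part of $b\Hh$, and so $\Delta\equiv0$. This contradicts (\ref{nondeg}). \qed

\subsection{Absence of poles}

Since $R$ is not a polynomial, it has an irreducible polar hypersurface $\Sigma=\{q=0\}\subset\C^n$ of some order $B\ge1$. Put $P=q^BR$.

Take (\ref{refl}) with $l=d+1$, near a boundary point where $R$ is holomorphic. The function $\langle R(x^*),Z_\eta^{d+1}R(x)\rangle-\overline{\phi(x)}$ is antiholomorphic in $w$ and has zero boundary values, so it vanishes. We polarize this identity. For generic $y=(\zeta,\omega)\in\Hh$, the function
$$x\mapsto\Big\langle R(x),\Big(\sum\eta_j\partial_{\zeta_j}+2i\langle\eta,z\rangle\partial_\omega\Big)^{d+1}R(y)\Big\rangle$$
is then a polynomial on $Q_y$. After multiplication by $q(x)^B$ it vanishes on $\Sigma\cap Q_y$. The operator applied to $R(y)$ is a constant derivation along $Q_x$. Also $Q_x$ meets $\Hh$ for generic $x\in\Sigma$, because such $x$ lies outside $\overline\Hh$. We conclude:
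\begin{itemize}
\item[$(*)$] for generic $x\in\Sigma$, the function $y\mapsto\langle R(y),P(x)\rangle$ is a polynomial of degree at most $d$ on $Q_x$.
\end{itemize}

Multiplying by $q(y)^B$, we see that $\langle P(y),P(x)\rangle=0$ for orthogonal points $x,y$ of a Zariski open part of $\Sigma$. Since $a\le n-1=\dim\Sigma$ and $P\not\equiv0$ on $\Sigma$, Lemma \ref{Orth} shows that $\overline\Sigma=b^\perp$ for a null point $b$. Thus every polar hypersurface of $R$ has the form $Q_b$ with $b\in b\Hh$.

Translate $b$ to the origin, so that $q=w$. The other polar hyperplanes miss the origin, so $P=w^BR$ is holomorphic there. Let $P_\nu(z)$ be the nonzero homogeneous part of $P(z,0)$ of lowest degree $\nu$. By $(*)$, the function
$$\big\langle P(\zeta,2i\langle\zeta,z\rangle),P(z,0)\big\rangle$$
is a polynomial in $\zeta$ of degree at most $d+B$. Its part of bidegree $(\nu,\nu)$ in $(\zeta,\bar z)$ is $\langle P_\nu(\zeta),P_\nu(z)\rangle$, which is not zero. Hence $\nu\le d+B$.

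On the other hand, the Laurent series of $\partial_w^kR$ contains a nonzero multiple of $P_\nu(z)w^{-B-k}$, which has weight $\nu-2B-2k$. By (a), it contains no term of weight less than $s-2k$. So $\nu\ge s+2B\ge d+2B$. This contradicts $B\ge1$, and Proposition \ref{Liou} is proved.

\section{Proof of Theorem \ref{Main}}\label{Final}

Assume (i), and suppose that $f\notin C^\infty(\overline\Omega)$. Proposition \ref{Blowup} gives a model pair with $\partial_w^kR\not\equiv0$. By Proposition \ref{Liou}, $R$ is a polynomial. By (a), $\partial_w^kR\to0$ as $\im w\to\infty$ on each vertical line, so $\partial_w^kR\equiv0$. This contradiction proves (iii). Clearly (iii) implies (ii).

Assume (ii), with $1/2<\alpha<1$. The function $\delta'$ vanishes on $b\Omega$, and its Laplacian is $O(|df|^2)=O(\delta^{2\alpha-2})$, where $2\alpha-2>-1$. The standard estimates of the Green function give $\delta'\in C^1(\overline\Omega)$. By the Hopf lemma, $\varphi=\log(\delta'/\delta)$ is continuous on $\overline\Omega$. So its oscillation on $g$-balls of radius $1$ tends to $0$ at the boundary. By interpolation, $|g-h|_g=|\partial\bar\partial\varphi|_g\to0$, which gives (i). Theorem \ref{Main} is proved.

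\medskip

We finish by showing that the bound $N<2n$ cannot be improved. The last implication did not use this bound. So J. D'Angelo's proper embeddings \cite{DA}
$$(x_1,\dots,x_{n-1},\,x_n\cos\theta,\,x_nx\sin\theta),\qquad0<\theta<\pi/2,$$
of $\B^n$ into $\B^{2n}$ are uniform immersions. They are not totally geodesic, so Theorem \ref{Rigid} fails for $N=2n$.

For Theorem \ref{Main}, take points $p_j\in b\B^n$ and smooth cutoff functions $\chi_j$ with disjoint supports, such that $\chi_j=1$ near $p_j$. Let $\phi_j$ be the involution of $\B^n$ which exchanges $0$ and $(1-r_j)p_j$. The derivatives of $(1-\chi_j)\phi_j$ on $\overline{\B^n}$ are bounded independently of $r_j$. So if $\varepsilon_j\to0$ fast enough, the sums
$$c=\sum\varepsilon_j(1-\chi_j)\phi_j,\qquad\psi=\sum\varepsilon_j^2\chi_j^2$$
are smooth on $\overline{\B^n}$ and have compactly supported smooth extensions which are small in $C^2$. The domain
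$$\Omega'=\{(x,y)\in\C^{2n}:|x|^2+|y-c(x)|^2<1+\psi(x)\}$$
is then strictly convex. The mapping $f(x)=(x,\sum\varepsilon_j\phi_j(x))$ sends $b\B^n$ into $b\Omega'$, because $|\phi_j|=1$ on the sphere. By the maximum principle it maps $\B^n$ properly into $\Omega'$.

Take $r_j=\varepsilon_j^{2/3}$. Then $\|\varepsilon_j\phi_j\|_{C^1}\lesssim\varepsilon_j^{1/3}$, so $f\in C^1(\overline{\B^n})$. The second derivative of $f$ at $p_j$ is of order $\varepsilon_j^{-1/3}$. Thus $f$ satisfies (i) and (ii), but not (iii).

\end{document}
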